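\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\pn}{\mathcal{P}_n}
\newcommand{\pint}{\mathcal{P}_n^{int}}
\newcommand{\fs}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[Characteristic polynomials of large matrices]{On the characteristic polynomials of large matrices over $\F_q[t]$ and the singular series.}
\author{Claude}
\date{Autonomous unpublished manuscript}

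\begin{abstract}
Let $A$ be a uniformly random $n\times n$ matrix over $\F_q[t]$ with entries of degree at most $k$. We determine the distribution of the whole characteristic polynomial of $A$ for large $n$. Up to total variation distance $O(q^{-\sqrt n/160})$, it is the uniform distribution weighted by an explicit Euler product. This holds for every finite field, uniformly in $k\geq1$. It follows that almost every polynomial allowed by the degree bounds is a characteristic polynomial, and that for fixed $k$ the ring $\F_q[t][A]$ is a Dedekind domain with limiting probability $(1-q^{-2})\prod_{i\geq1}(1-q^{-i})$. The proof compares sheaves on spectral curves with Hilbert schemes of points on a surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Characteristic polynomials and spectral curves.}
Fix a finite field $\F_q$ and let $k\geq1$. Let $\mm_n$ be the set of $n\times n$ matrices over $\F_q[t]$ whose entries have degree at most $k$. The characteristic polynomial $f_A:=\det(x-A)$ of $A\in\mm_n$ lies in
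\[\pn:=\{x^n+c_1x^{n-1}+\cdots+c_n\mid c_i\in\F_q[t],\ \deg c_i\leq ki\}.\]
Let $N(f)$ be the number of $A\in\mm_n$ with $f_A=f$. Its average over $\pn$ is
\[|\mm_n|/|\pn|=q^{(k+2)n(n-1)/2}.\]

Let $\pi:S\to\p^1$ be the total space of $\mo_{\p^1}(k)$. Its part over $t\neq\infty$ is $\A^2=\operatorname{Spec}\F_q[t,x]$. Each $f\in\pn$ is a section of $\pi^*\mo(kn)$, and its zero scheme is the \emph{spectral curve} $C_f\subset S$. This is a projective curve, finite and flat of degree $n$ over $\p^1$. It is geometrically integral exactly when $f$ is absolutely irreducible, and we write $\pint$ for the set of such $f$. For $k=1$ the $C_f$ are the plane curves of degree $n$ missing a fixed point, and $N(f)$ counts their linear determinantal representations of the form $x-A$.

For a closed point $P\in S$ put
\[Z_{P,f}(s):=\sum_I s^{\dim_{\F_q}\mo_{S,P}/I},\]
where $I$ runs over the ideals of finite colength in $\mo_{S,P}$ containing a local equation of $C_f$. This series is $1$ if $P\notin C_f$, and it is $(1-s^{\deg P})^{-1}$ if $P$ is a smooth point of $C_f$. We define the \emph{singular series} of $f\in\pint$ by
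\begin{equation}\label{defS}
\fs(f):=\prod_{d\geq1}\ \prod_{\deg P=d}\Big(Z_{P,f}(q^{-1})\prod_{i\geq2}(1-q^{-id})\Big).
\end{equation}
The product converges in the order written (Lemma \ref{conv}). For $f\notin\pint$ we put $\fs(f):=0$.

\subsection{Motivation and the main result.}
Matrices with a given characteristic polynomial have mostly been counted in two settings.
\begin{enumerate}
\item[(A)] \emph{Matrices over $\F_q$}, which is the case $k=0$. Reiner \cite{Re} and Gerstenhaber \cite{Ger} found an exact product formula. For large $n$ the characteristic polynomial resembles a uniformly random polynomial, apart from its factors of small degree. See Hansen--Schmutz \cite{HS} and Gorodetsky--Rodgers \cite{GR}.

\item[(B)] \emph{Integer matrices with entries at most $H$ in absolute value.} For a fixed irreducible polynomial, Eskin--Mozes--Shah \cite{EMS} proved an asymptotic formula of order $H^{n(n-1)/2}$ as $H\to\infty$. Habegger--Ostafe--Shparlinski \cite{HOS} conjectured the bound $H^{n(n-1)/2+o(1)}$ uniformly in the polynomial. For recent work on this counting problem see \cite{BGS,Ha}, and for bounds on the number of distinct characteristic polynomials see \cite{MS}.
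\end{enumerate}

The asymptotic formula and the conjecture in (B) keep $n$ fixed. When $n$ grows and the entries stay bounded, particular properties such as irreducibility have been studied (see Eberhard \cite{Eb}). Abrams--Landau--Pommersheim--Srivastava \cite[\S6]{ALPS} ask how many characteristic polynomials occur among integer matrices of given size and height, and how many of these matrices can be similar to a given one. We study the corresponding problem over $\F_q[t]$.

\begin{ques}\label{question}
Let $k\geq1$. How is $f_A$ distributed in $\pn$ as $n\to\infty$? In particular, how many polynomials occur, and how large is $N(f)$ for a typical $f$?
\end{ques}

The condition $f_A=f$ consists of about $kn^2/2$ equations, of degrees up to $n$, in $(k+1)n^2$ unknowns over a fixed finite field. To our knowledge no asymptotic formula for $N(f)$ as $n\to\infty$ was known for any $k\geq1$. The following theorem answers Question \ref{question}.

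\begin{thm}[Corollary \ref{mainco}]\label{mainintro}
There is a constant $n_0=n_0(q)$ such that the following hold for all $n\geq n_0$ and $k\geq1$, with implied constants depending only on $q$.
\begin{itemize}
\item[(1)] We have
\[\sum_{f\in\pn}\left|\frac{N(f)}{|\mm_n|}-\frac{\fs(f)}{|\pn|}\right|=O\big(q^{-\sqrt n/160}\big).\]
\item[(2)] Let $1\leq m\leq\sqrt n/10$. Choose uniformly a subscheme $Z\subset S$ of length $m$, and then choose uniformly an $f\in\pn$ with $Z\subset C_f$. The law of $f$ is at total variation distance $O(q^{-m/16})$ from the law of $f_A$.
\end{itemize}
\end{thm}

\begin{coro}\label{almost}
For all $f\in\pn$ outside a subset of density $O(q^{-\sqrt n/320})$ we have
\[N(f)=\big(1+O(q^{-\sqrt n/640})\big)\,\fs(f)\,q^{(k+2)n(n-1)/2}>0.\]
Thus the number of distinct characteristic polynomials is asymptotic to $q^{kn(n+1)/2+n}$. Moreover, a sequence of subsets $\mathcal B_n\subset\pn$ has density tending to $0$ if and only if the probability that $f_A\in\mathcal B_n$ tends to $0$.
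\end{coro}

So the properties which hold for almost all polynomials are the same as those which hold for the characteristic polynomials of almost all matrices. Other probabilities do change, as the following Bertini theorem shows. The corresponding density for uniformly random $f$ is $\zeta_U(3)^{-1}$, by Poonen \cite{Po}.

\begin{coro}\label{bertini}
Fix $k\geq1$ and an open subscheme $U\subset S$. As $n\to\infty$, the probability that $C_{f_A}\cap U$ is smooth tends to
\[\zeta_U(4)^{-1}\prod_{i\geq3}\zeta_U(i)^{-1},\qquad\text{where }\zeta_U(i):=\prod_{P\in U}(1-q^{-i\deg P})^{-1}.\]
In particular $\F_q[t][A]$ is a Dedekind domain with limiting probability $(1-q^{-2})\prod_{i\geq1}(1-q^{-i})$.
\end{coro}

By the spectral correspondence, $N(f)$ is a constant times two factors. The first is the number of rank one torsion-free sheaves on $C_f$ with Euler characteristic $0$, and the second is the proportion of them without sections. The first is a class number and gives $\fs(f)$, much as in Gekeler's product formula for $2\times2$ matrices \cite{Gek}. We control it through the relative Hilbert scheme of points. For the second we twist by closed points and show that it is almost independent of $f$. This step is a form of Linnik's ergodic method (see \cite{EMV}). In rank two, the equidistribution of direct images of line bundles was studied by Shende--Tsimerman \cite{ST}.

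\begin{rem}
Our formula holds for almost all $f$, and we do not prove it for any prescribed $f$. We also make no claim about the questions over $\mathbb Z$. The exponents have not been optimized.
\end{rem}

\subsection{The plan of the paper.}
In \S2 we express $N(f)$ and $\fs(f)$ through sheaves on $C_f$, and reduce Theorem \ref{mainintro} to two estimates stated in Theorem \ref{main1}. In \S3 we compare $\fs(f)$ with the number of points of a Hilbert scheme of $C_f$. In \S4 we prove Theorem \ref{main1} and the two corollaries above. The appendices contain the proofs of two counting lemmas.

\subsection{Notations \& Conventions.}
\begin{itemize}
\item Implied constants in $O(\cdot)$ and $\ll$ depend only on $q$ unless a subscript says otherwise. We always take $n$ large in terms of $q$.

\item $\eta_j:=\prod_{i=1}^j(1-q^{-i})$ and $\eta:=\prod_{i\geq1}(1-q^{-i})$. Thus $|GL_j(\F_q)|=q^{j^2}\eta_j$ and $0\leq\eta_j-\eta\ll q^{-j}$.

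\item $\E$ and $\Pr$ refer to the uniform measure on $\pn$, while $\E_A$ and $\Pr_A$ refer to uniformly random matrices. We put $\rho(f):=N(f)|\pn|/|\mm_n|$, so that $\E\rho=1$. A product containing the factor $\fs(f)$ is taken to be zero for $f\notin\pint$.

\item Subschemes and sheaves are defined over $\F_q$. The length of a finite scheme $Z$ is $\ell(Z):=\dim_{\F_q}H^0(\mo_Z)$, and $X^{[m]}$ is the Hilbert scheme of subschemes of length $m$ in $X$.

\item The letter $P$ denotes a closed point of $S$, with residue field $\F_P$. When $P$ is understood we write $Q:=|\F_P|$ and $s_P:=s^{\deg P}$.
\end{itemize}

\section{The zeta function of $C_f$ and the singular series.}

\subsection{The zeta function of a spectral curve.}
Since $\pi_*\mo_{C_f}=\bigoplus_{i=0}^{n-1}\mo(-ki)$, the arithmetic genus $g$ of $C_f$ satisfies
\begin{equation}\label{genus}
g-1=kn(n-1)/2-n,\qquad |\mm_n|/|\pn|=q^{n^2+g-1}.
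\end{equation}

Let $\sigma_d$ be the number of closed points of degree $d$ on $S$. From $|S(\F_{q^d})|=q^{2d}+q^d$ we get
\begin{equation}\label{zetaS}
\prod_{d\geq1}(1-s^d)^{\sigma_d}=(1-qs)(1-q^2s),\qquad
\lambda_d:=\frac{\sigma_d}{q^d}=\frac{q^d}{d}+O(1).
\end{equation}
Let $\nu_d(f)$ be the number of closed points of degree $d$ on $C_f$, and let $\Delta_d(f):=|\nu_d(f)-\lambda_d|$. Weil's bound
$\big||C(\F_{q^d})|-q^d-1\big|\leq2gq^{d/2}$
holds for every geometrically integral projective curve $C$ of arithmetic genus $g$ (see \cite{AP}). Hence
\begin{equation}\label{weil}
\Delta_d(f)\ll kn^2q^{d/2}\qquad\text{for }f\in\pint.
\end{equation}

Put $a_m(f):=|C_f^{[m]}(\F_q)|$, with $a_m=0$ for $m<0$, and
\[Z_f(s):=\sum_{m\geq0}a_m(f)s^m=\prod_PZ_{P,f}(s).\]

\begin{lemma}\label{conv}
Let $f\in\pint$. Each $Z_{P,f}(s)$ converges for $|s|<1$. The product (\ref{defS}) converges, and
\[\fs(f)=\eta^2\lim_{s\to1/q}(1-qs)Z_f(s).\]
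\end{lemma}
\begin{proof}
Let $\mo$ be a local ring of $C_f$, with normalization $\widetilde\mo$ and conductor $\mathfrak c$. An ideal $I\subset\mo$ of colength $m$ lies between $\mathfrak cI\widetilde\mo$ and $I\widetilde\mo$. The ideal $I\widetilde\mo$ has colength at most $m+\dim\widetilde\mo/\mo$ in the semilocal principal ideal domain $\widetilde\mo$, so the number of choices for it is bounded by a polynomial in $m$. The quotient $I\widetilde\mo/\mathfrak cI\widetilde\mo\cong\widetilde\mo/\mathfrak c$ has a fixed finite size. This proves the first claim.

By (\ref{zetaS}),
\[(1-s)(1-qs)Z_f(s)=\prod_{d\geq1}\ \prod_{\deg P=d}Z_{P,f}(s)\big(1-(s/q)^d\big).\]
For large $d$ the $d$-th factor is $(1-s^d)^{-\nu_d}(1-(s/q)^d)^{\sigma_d}$. By (\ref{weil}) its logarithm is $O_f(q^{d/2}|s|^d+q^d|s|^{2d})$. So the product converges locally uniformly on $|s|<q^{-1/2}$. Now set $s=1/q$ and multiply by the absolutely convergent product
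\[\prod_P\prod_{i\geq3}(1-Q^{-i})=\prod_{i\geq3}(1-q^{1-i})(1-q^{2-i})=\frac{\eta^2}{1-q^{-1}}.\qedhere\]
\end{proof}

\subsection{Torsion-free sheaves of rank one.}
For $f\in\pint$ and $e\in\mathbb Z$, let $J_e=J_e(f)$ be the set of isomorphism classes of rank one torsion-free sheaves $L$ on $C_f$ with $\chi(L)=e$. The endomorphisms of such an $L$ form a finite subring of the function field of $C_f$, in which $\F_q$ is algebraically closed. Therefore $\Aut L=\F_q^*$.

The first part of the next proposition is the class number formula for Gorenstein curves (cf. \cite{Ga}). The second extends to singular curves an inequality of Niederreiter--Xing \cite{NX}.

\begin{prop}\label{class}
Let $f\in\pint$.
\begin{itemize}
\item[(1)] The set $J_e$ is finite, its size $h=h(f)$ does not depend on $e$, and
\[\fs(f)=\eta^2\,\frac{q^{1-g}h}{q-1}.\]
\item[(2)] For $e\geq0$, at most $hq^{-e/2}(\sqrt q-1)^{-2}$ sheaves in $J_e$ have $H^1\neq0$. The same bound holds for the sheaves in $J_{-e}$ with $H^0\neq0$.
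\end{itemize}
\end{prop}
\begin{proof}
By (\ref{weil}) the curve $C_f$ has smooth closed points of every large degree, hence a line bundle of degree $1$. Tensoring with it identifies all the sets $J_e$.

The dualizing sheaf $\omega$ of $C_f$ is invertible. So subschemes of length $g-1-e$ correspond to nonzero subsheaves of $\omega$ with Euler characteristic $e$. By Serre duality, exactly $(q^{h^1(L)}-1)/(q-1)$ subsheaves of $\omega$ are isomorphic to a given $L$. Thus for every $e\in\mathbb Z$
\begin{equation}\label{be}
b_e:=a_{g-1-e}=\sum_{L\in J_e}\frac{q^{h^1(L)}-1}{q-1}.
\end{equation}
For $e<0$ each summand is at least $1$, so $J_e$ is finite.

The involution $L\mapsto\mathcal Hom(L,\omega)$ exchanges $J_e$ with $J_{-e}$ and $h^0$ with $h^1$. Since $h^0(L)=h^1(L)+e$ on $J_e$, we get $b_{-e}=q^eb_e+h(q^e-1)/(q-1)$. Therefore
\begin{equation}\label{RR}
s^{1-g}Z_f(s)=b_0+\sum_{e=1}^{g-1}b_e(s^{-e}+q^es^e)+\frac{hs}{(1-s)(1-qs)}.
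\end{equation}
Together with Lemma \ref{conv} this gives (1).

Let $\widetilde C$ be the normalization of $C_f$. Its zeta function is a polynomial divided by $(1-s)(1-qs)$. This polynomial has value $1$ at $0$ and, by Weil's theorem, has no zero in $|s|<q^{-1/2}$. Hence $Z_{\widetilde C}(q^{-1/2})\leq0$. On the other hand
\[\frac{Z_f(s)}{Z_{\widetilde C}(s)}=\prod_{P\in\operatorname{Sing}C_f}\Big(Z_{P,f}(s)\prod_{\widetilde P\mapsto P}(1-s^{\deg\widetilde P})\Big)\]
is holomorphic on $|s|<1$ by Lemma \ref{conv}, and positive for $0<s<1$. So $Z_f(q^{-1/2})\leq0$, and (\ref{RR}) gives
\[b_0+2\sum_{e\geq1}q^{e/2}b_e\leq\frac h{(\sqrt q-1)^2}.\]
By (\ref{be}) at most $b_e$ sheaves in $J_e$ have $H^1\neq0$. This proves the first claim of (2), and the second follows by duality.
\end{proof}

\subsection{To relate matrices to sheaves.}
For $0\leq e\leq n$ define
\[V_e:=\mo_{\p^1}^{\oplus e}\oplus\mo_{\p^1}(-1)^{\oplus(n-e)},\qquad\mm_{n,e}:=\Hom(V_e,V_e(k)).\]
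Then $\mm_{n,0}=\mm_n$, and counting entries gives
\[|\mm_{n,e}|=|\mm_n|,\qquad|\Aut V_e|=q^{n^2}\eta_e\eta_{n-e}.\]

Let $f\in\pint$. We recall the spectral correspondence \cite[Proposition 3.6]{BNR}. The functor $L\mapsto(\pi_*L,x)$ identifies rank one torsion-free sheaves on $C_f$ with pairs $(V,A)$, where $V$ is a vector bundle on $\p^1$ and $A:V\to V(k)$ has characteristic polynomial $f$. This holds over any field. Indeed the Cayley--Hamilton theorem makes $V$ a $\pi_*\mo_{C_f}$-module, which is torsion-free of rank one because $C_f$ is integral and $V$ has rank $n$.

Let $J_e^\circ\subset J_e$ consist of those $L$ with $\pi_*L\cong V_e$. By Grothendieck's splitting theorem, a sheaf $L\in J_e$ lies in $J_e^\circ$ if and only if
\[H^1(L)=0\quad\text{and}\quad H^0(L\otimes\pi^*\mo(-1))=0.\]
The second sheaf has Euler characteristic $e-n$. So Proposition \ref{class} (2) gives
\begin{equation}\label{generic}
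1-|J_e^\circ|/h\ll q^{-e/2}\qquad\text{for }0\leq e\leq n/2.
\end{equation}
The set $J_0^\circ$ consists of the $L\in J_0$ with $H^0(L)=0$. We define
\[\vartheta(f):=|J_0^\circ|/h.\]

\begin{lemma}\label{orbit}
Let $f\in\pint$. Each $L\in J_e^\circ(f)$ comes from exactly
\[\frac{\eta_e\eta_{n-e}}{\eta^2}\cdot\frac{|\mm_n|}{|\pn|}\cdot\frac{\fs(f)}{h(f)}\]
elements of $\mm_{n,e}$. In particular
\begin{equation}\label{rho}
\rho(f)=\eta_n\eta^{-2}\,\vartheta(f)\fs(f),
\end{equation}
and
\begin{equation}\label{upper}
\E\fs\leq1+O(q^{-n/4}).
\end{equation}
\end{lemma}
\begin{proof}
The elements in question form one orbit of $\Aut V_e$, with stabilizer $\Aut L=\F_q^*$. Their number is $q^{n^2}\eta_e\eta_{n-e}/(q-1)$, which equals the stated expression by (\ref{genus}) and Proposition \ref{class} (1). Taking $e=0$ gives (\ref{rho}). For $e=\lfloor n/2\rfloor$, summing over $L$ and $f$ gives $\E[\fs\,|J_e^\circ|/h]\leq1$, because $\eta_e\eta_{n-e}\geq\eta^2$. Now (\ref{upper}) follows from (\ref{generic}).
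\end{proof}

We normalize the point count of the Hilbert scheme by
\[X_m(f):=\eta^2q^{-m}a_m(f).\]
The following theorem is proved in \S4.

\begin{thm}\label{main1}
Let $1\leq m\leq\sqrt n/10$. Then
\begin{itemize}
\item[(1)] $\E X_m=1+O(q^{-m/4})$ and $\E|\fs-X_m|\ll q^{-m/16}$;
\item[(2)] $\E\big[\fs\,|\vartheta-\eta|\big]\ll q^{-\sqrt n/160}$.
\end{itemize}
\end{thm}

\begin{coro}\label{mainco}
We have $\E|\rho-\fs|\ll q^{-\sqrt n/160}$, and $\E|\rho-X_m|\ll q^{-m/16}$ for $1\leq m\leq\sqrt n/10$.
\end{coro}
\begin{proof}
By (\ref{rho}) we have $|\rho-\fs|\ll\fs\,(|\vartheta-\eta|+q^{-n})$ on $\pint$. So Theorem \ref{main1} (2) and (\ref{upper}) give
\[\E\big[\one_{\pint}|\rho-\fs|\big]\ll q^{-\sqrt n/160}.\]
Theorem \ref{main1} (1) with $m=\lfloor\sqrt n/10\rfloor$ gives $\E\fs=1+O(q^{-\sqrt n/160})$. Since $\E\rho=1$, the contribution of $\pn\setminus\pint$ to $\E|\rho-\fs|$ is
\[1-\E[\one_{\pint}\rho]\ll q^{-\sqrt n/160}.\]
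This proves the first bound. The second follows from it and Theorem \ref{main1} (1).
\end{proof}

The first bound is Theorem \ref{mainintro} (1). By Lemma \ref{interp} below, every subscheme of length $m\leq n$ lies on the same number of curves $C_f$. Hence the random polynomial of Theorem \ref{mainintro} (2) has density $X_m/\E X_m$, which is at $L^1$-distance $|1-\E X_m|$ from $X_m$. So the second bound gives Theorem \ref{mainintro} (2).

\section{Some estimates on the Hilbert schemes of points.}

\subsection{The Hilbert scheme of points on $S$.}
We use the following formula of Lustig \cite{Lu} (see also \cite{Go}). As $I$ runs over all ideals of finite colength in $\mo_{S,P}$,
\begin{equation}\label{lustig}
\sum_Is^{\dim_{\F_q}\mo_{S,P}/I}=\prod_{i\geq1}(1-Q^{i-1}s_P^i)^{-1}.
\end{equation}
Call a finite scheme \emph{fat} if none of its connected components is reduced. The empty scheme is fat. Every finite scheme is uniquely the disjoint union of a reduced scheme and a fat one, which we call its \emph{fat part}.

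\begin{lemma}\label{hilb}
For $m\geq0$ we have
\[0\leq\eta^{-2}-q^{-2m}|S^{[m]}(\F_q)|\ll q^{-m/4}.\]
The number of $Z\in S^{[m]}(\F_q)$ whose fat part has length greater than $m/2$ is $O(q^{2m-m/8})$.
\end{lemma}
\begin{proof}
By (\ref{lustig}) and (\ref{zetaS}),
\[\sum_{m\geq0}q^{-2m}|S^{[m]}(\F_q)|\,u^m=\frac1{1-u}\prod_{i\geq1}\frac1{1-q^{-i}u^i}\prod_{i\geq2}\frac1{1-q^{1-i}u^i}.\]
The factor after $1/(1-u)$ has nonnegative coefficients, converges for $|u|<q^{1/2}$, and equals $\eta^{-2}$ at $u=1$. This gives the first claim.

By (\ref{lustig}), at most $p(j)Q^{j-1}$ subschemes of length $j\deg P$ are supported at $P$, where $p(j)$ is the partition function. Hence
\[\sum_{Y\text{ fat}}q^{-7\ell(Y)/4}\leq\prod_P\Big(1+\sum_{j\geq2}p(j)Q^{-1-3j/4}\Big)=\prod_P\big(1+O(Q^{-5/2})\big)\ll1.\]
So $S$ has $O(q^{7j/4})$ fat subschemes of length $j$. The number in the second claim is therefore $\ll\sum_{j>m/2}q^{7j/4}q^{2(m-j)}\ll q^{2m-m/8}$.
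\end{proof}

\subsection{The relative Hilbert scheme over $\pn$.}
The pairs $(Z,f)$ with $Z\subset C_f$ are the points of a relative Hilbert scheme. In (\ref{be}) we sorted them by the associated sheaf, and we now sort them by $Z$. The same two projections are used in \cite[\S3]{Yu} to study the cohomology of moduli spaces of one-dimensional sheaves.

The section $x$ of $\pi^*\mo(k)$, together with $H^0(\p^1,\mo(k))$, embeds $S$ in $\p^{k+1}$. The image is the cone over the rational normal curve with its vertex $o$ removed. Restriction to $S$ gives an affine-linear surjection
\begin{equation}\label{forms}
\{\text{forms of degree $n$ on $\p^{k+1}$ in which $x^n$ has coefficient $1$}\}\longrightarrow\pn.
\end{equation}

\begin{lemma}\label{interp}
Let $Y\subset S$ be a finite subscheme with $\ell(Y)\leq n$. The restriction of a uniformly random $f\in\pn$ is uniformly distributed in $H^0(Y,\pi^*\mo(kn)|_Y)$. In particular $\Pr(Y\subset C_f)=q^{-\ell(Y)}$.
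\end{lemma}
\begin{proof}
Forms of degree $n$ restrict surjectively to any finite subscheme of length at most $n+1$ \cite[Lemma 2.1]{Po}. Apply this to $Y\sqcup\{o\}$ and use (\ref{forms}).
\end{proof}

Let $X'_m(f)$ be defined like $X_m(f)$, but counting only the subschemes whose fat part has length at most $m/2$. For $m\leq n$, Lemmas \ref{hilb} and \ref{interp} give
\begin{equation}\label{Xm}
0\leq X_m'\leq X_m\leq q^m,\quad\E X_m=1+O(q^{-m/4}),\quad\E(X_m-X_m')\ll q^{-m/8}.
\end{equation}

We measure how far the point counts of $C_f$ are from their expected values by
\[\Sigma(f):=\sum_{d\geq1}\Delta_d(f)\,q^{-3d/4}.\]

\begin{lemma}\label{tail}
For $\epsilon>0$ and $1\leq m\leq\sqrt n/10$ we have
\[\Pr\big(f\notin\pint\text{ or }\Sigma(f)>\epsilon m\big)\ll_\epsilon q^{-2m}.\]
\end{lemma}
We prove Lemma \ref{tail} in Appendix \ref{appA}.

\subsection{To relate $\fs(f)$ to $C_f^{[m]}$.}
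The next proposition places no restriction on the singularities of $C_f$.

\begin{prop}\label{compare}
There is an $\epsilon>0$, depending only on $q$, such that for every $m\geq1$ and every $f\in\pint$ with $\Sigma(f)\leq\epsilon m$ we have
\[X_m'(f)\leq\big(1+O(q^{-m/16})\big)\fs(f)\qquad\text{and}\qquad\fs(f)\gg q^{-m/64}.\]
\end{prop}
\begin{proof}
For a fat subscheme $Y\subset C_f$ put
\[F_Y(s):=\prod_{P\in C_f\setminus Y}(1+s_P),\qquad G_Y(s):=(1-qs)F_Y(s).\]
Sorting subschemes by their fat part gives
\begin{equation}\label{fat}
Z_f(s)=\sum_Ys^{\ell(Y)}F_Y(s).
\end{equation}
By (\ref{zetaS}),
\begin{align*}
\log G_Y(s)={}&\sum_{d\geq1}\Big(\nu_d\log(1+s^d)+\sigma_d\log\big(1-(s/q)^d\big)\Big)\\
&-\log(1-s)-\sum_{P\in Y}\log(1+s_P).
\end{align*}
By (\ref{weil}) this continues $\log G_Y$ holomorphically to $|s|<q^{-1/2}$. Let $|s|\leq q^{-3/4}$. The $d$-th term of the first sum is
\[(\nu_d-\lambda_d)s^d+O\big((\nu_d+1)|s|^{2d}\big)\ll\Delta_dq^{-3d/4}+q^{-d/2}.\]
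By H\"older's inequality the last sum is
\[\ll\sum_{P\in Y}Q^{-3/4}\leq\ell(Y)^{3/4}\Big(\sum_{P\in S}Q^{-3}\Big)^{1/4}\ll\ell(Y)^{3/4}.\]
Hence there is a constant $K=K(q)$ with
\begin{equation}\label{logG}
|\log G_Y(s)|\leq K\big(1+\Sigma(f)+\ell(Y)^{3/4}\big)\qquad\text{for }|s|\leq q^{-3/4}.
\end{equation}
We take $\epsilon:=(\log q)/(64K)$.

Let $\ell(Y)\leq m/2$ and $j:=m-\ell(Y)\geq m/2$. Moving the contour in Cauchy's formula to $|s|=q^{-3/4}$, we find that the coefficient of $s^j$ in $F_Y$ is
\[q^jG_Y(1/q)+O\Big(q^{3j/4}\max_{|s|=q^{-3/4}}|G_Y(s)|\Big).\]
The number $G_Y(1/q)$ is positive. By (\ref{logG}), the ratio of the error to the main term is
\[\ll q^{-j/4}\exp\big(2K(\epsilon m+m^{3/4})\big)\leq q^{-3m/32}\exp(2Km^{3/4})\ll q^{-m/16}.\]
Therefore
\[X'_m(f)\leq\big(1+O(q^{-m/16})\big)\,\eta^2\sum_{\ell(Y)\leq m/2}q^{-\ell(Y)}G_Y(1/q).\]
All terms of (\ref{fat}) are positive for $0<s<1/q$. Multiply (\ref{fat}) by $1-qs$, keep the finitely many terms with $\ell(Y)\leq m/2$, and let $s$ increase to $1/q$. By Lemma \ref{conv} we get
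\[\eta^2\sum_{\ell(Y)\leq m/2}q^{-\ell(Y)}G_Y(1/q)\leq\fs(f).\]
This proves the first inequality. The second follows from the term $Y=\emptyset$ and (\ref{logG}).
\end{proof}

\section{Proof of the main theorem.}
Throughout this section $\epsilon$ is the constant of Proposition \ref{compare}.

\subsection{The computation for $\fs$.}
\begin{proof}[Proof of Theorem \ref{main1} (1)]
The mean of $X_m$ is given in (\ref{Xm}). Write $y_+:=\max(y,0)$. If $f\in\pint$ and $\Sigma(f)\leq\epsilon m$, then $(X_m'-\fs)_+\ll q^{-m/16}\fs$ by Proposition \ref{compare}. The remaining $f$ have probability $O(q^{-2m})$ by Lemma \ref{tail}, and for them we use $X_m'\leq q^m$. By (\ref{Xm}) and (\ref{upper}) we get
\[\E(X_m-\fs)_+\ll q^{-m/8}+q^{-m/16}+q^{-m}\ll q^{-m/16}.\]
Using (\ref{Xm}) and (\ref{upper}) again,
\[\E|X_m-\fs|=2\,\E(X_m-\fs)_++\E\fs-\E X_m\ll q^{-m/16}.\qedhere\]
\end{proof}

\subsection{The computation for $\vartheta$.}
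In this subsection we fix
\[e:=\lfloor\sqrt n/5\rfloor,\qquad Q:=q^e.\]
Let $\Pi$ be the set of closed points of degree $e$ in $\A^2\subset S$, and let $\lambda:=|\Pi|/Q$. Then $|\Pi|\leq Q^2$ and $\lambda\gg Q/e$.

We trivialize each summand of $V_e$ over $\A^1$ in the standard way. An element $A\in\mm_{n,e}$ then becomes a matrix $(A_{ij})$ over $\F_q[t]$ with
\begin{equation}\label{degrees}
\deg A_{ij}\leq\begin{cases}k+1,&i\leq e<j,\\ k-1,&j\leq e<i,\\ k,&\text{otherwise,}\end{cases}
\end{equation}
and the first $e$ basis vectors form a basis of $H^0(V_e)$. For an $\F_q[t,x]$-module $R$ and $u\in R^n$, we write $uA=xu$ if $\sum_iA_{ij}u_i=xu_j$ for all $j$.

The next lemma counts surjections onto a finite module, as in the moment method for random cokernels (cf. \cite{Wo}).

\begin{lemma}\label{moment}
Let $A$ be uniformly random in $\mm_{n,e}$, and let $R$ be an $\F_q[t,x]$-module with $\dim_{\F_q}R\leq2e$. For $u\in R^n$ put $w(u):=\Pr_A(uA=xu)$ if the entries of $u$ generate the module $R$, and $w(u):=0$ otherwise. Then
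\[\sum_{u\in R^n}\big|w(u)-|R|^{-n}\big|\leq q^{7e^2-n}.\]
\end{lemma}
We prove Lemma \ref{moment} in Appendix \ref{appB}.

For $P\in\Pi$ and $u\in\F_P^n$ define
\[\xi(u):=\one[u_1,\dots,u_e\text{ are linearly independent over }\F_q]-\eta_e.\]
Then $|\xi|\leq1$, and $\xi$ has mean zero on $\F_P^n$. For $A\in\mm_{n,e}$ define
\[T(A):=\frac1{Q-1}\sum_{P\in\Pi}\ \sum_{\substack{0\neq u\in\F_P^n\\ uA=xu}}\xi(u).\]

\begin{lemma}\label{variance}
We have $\E_AT(A)^2\ll\lambda$.
\end{lemma}
\begin{proof}
Expand $T(A)^2$ as a sum over two pairs $(P,u)$ and $(P',u')$.

First take the terms with $P=P'$ and $u'\in\F_P^*u$. By Lemma \ref{moment} with $R=\F_P$ we have $\sum_uw(u)\leq2$. So these terms contribute at most $2|\Pi|/(Q-1)\leq4\lambda$ to the mean.

The remaining terms are exactly those for which the elements $(u_i,u_i')$ generate the module $R=\F_P\oplus\F_{P'}$. Indeed, if $P\neq P'$ they generate if and only if $u$ and $u'$ are both nonzero. If $P=P'$ they generate if and only if $u$ and $u'$ are linearly independent over $\F_P$. The function $\xi(u)\xi(u')$ has mean zero on $R^n$. By Lemma \ref{moment}, each choice of $(P,P')$ therefore contributes at most $q^{7e^2-n}$ in absolute value. The total is at most $q^{7e^2+4e-n}\leq1$.
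\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} (2)]
Let $\nu(f)$ be the number of points of $\Pi$ on $C_f$. Let $\mg$ be the set of $f\in\pint$ such that $\nu(f)\geq\lambda/2$ and no point of $\Pi$ is a singular point of $C_f$.

We first discard the complement of $\mg$. By Lemma \ref{interp}, the variable $\nu$ has mean $\lambda$ and variance at most $\lambda$, and a given $P\in\Pi$ is a singular point of $C_f$ with probability $Q^{-3}$. Put $m:=\lfloor e/2\rfloor$. Chebyshev's inequality and Lemma \ref{tail} give
\[\Pr(f\notin\mg)\ll\lambda^{-1}+Q^{-1}+q^{-2m}\ll eq^{-e}.\]
By Theorem \ref{main1} (1) and the bound $X_m\leq q^m$,
\begin{equation}\label{bad}
\E[\one_{\pn\setminus\mg}\,\fs]\leq\E|\fs-X_m|+q^m\Pr(f\notin\mg)\ll q^{-e/32}.
\end{equation}

Now let $f\in\mg$. For $L\in J_e(f)$ put
\[T(L):=\sum_{P\in\Pi\cap C_f}\big(\one[H^0(L(-P))=0]-\eta_e\big).\]
Each $P$ in this sum is a smooth point of degree $e$, so $L\mapsto L(-P)$ is a bijection $J_e\to J_0$. Hence
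\begin{equation}\label{invariance}
\frac1h\sum_{L\in J_e}T(L)=\nu(f)\big(\vartheta(f)-\eta_e\big).
\end{equation}

We claim that $T(L)=T(A)$ if $L\in J_e^\circ$ comes from $A\in\mm_{n,e}$. Over $\A^2$ the sheaf $L$ is the module $\F_q[t]^n$ on which $x$ acts by $A$. So the nonzero $u\in\F_P^n$ with $uA=xu$ are the surjections $L\to\F_P$. There are none if $P\notin C_f$. If $P\in C_f$, then $L$ is invertible at $P$, so there are $Q-1$ of them and each has kernel $L(-P)$. Such a surjection sends our basis of $H^0(L)=H^0(V_e)$ to $u_1,\dots,u_e$. Thus $H^0(L(-P))=0$ if and only if these elements are linearly independent over $\F_q$. This proves the claim.

Since $|T(L)|\leq\nu(f)$ and $\nu(f)\geq\lambda/2$, equations (\ref{invariance}) and (\ref{generic}) give
\[|\vartheta(f)-\eta_e|\leq\frac2{\lambda h}\sum_{L\in J_e^\circ}|T(L)|+O(q^{-e/2}).\]
We multiply by $\fs(f)$ and average. By Lemma \ref{orbit}, the claim and Lemma \ref{variance},
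\[\E\Big[\one_{\mg}\frac{\fs}h\sum_{L\in J_e^\circ}|T(L)|\Big]\leq\E_A|T(A)|\ll\lambda^{1/2}.\]
Using (\ref{upper}) and $\eta_e-\eta\ll q^{-e}$ we obtain
\[\E\big[\one_\mg\,\fs\,|\vartheta-\eta|\big]\ll\lambda^{-1/2}+q^{-e/2}\ll q^{-e/3}.\]
As $|\vartheta-\eta|\leq1$, this and (\ref{bad}) give the bound $O(q^{-e/32})=O(q^{-\sqrt n/160})$.
\end{proof}

This completes the proof of Theorem \ref{main1}, and hence of Theorem \ref{mainintro}.

\subsection{The computation for the corollaries.}
\begin{proof}[Proof of Corollary \ref{almost}]
By Lemma \ref{tail} and Proposition \ref{compare}, for $1\leq m\leq\sqrt n/10$ we have
\begin{equation}\label{lower}
\fs\gg q^{-m/64}\quad\text{outside a set of density }O(q^{-2m}).
\end{equation}
By Corollary \ref{mainco} and Markov's inequality, $|\rho-\fs|\leq q^{-\sqrt n/320}$ outside a set of density $O(q^{-\sqrt n/320})$. Taking $m=\lfloor\sqrt n/10\rfloor$ in (\ref{lower}) gives the formula for $N(f)$, and so the number of characteristic polynomials.

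Let $\beta$ be the density of $\mathcal B_n$, and let $\alpha:=\E[\one_{\mathcal B_n}\rho]$ be the probability that $f_A\in\mathcal B_n$. By Corollary \ref{mainco}, (\ref{Xm}) and (\ref{lower}),
\[\alpha\leq q^m\beta+O(q^{-m/16}),\qquad\beta\ll q^{m/64}\big(\alpha+q^{-\sqrt n/160}\big)+q^{-2m}.\]
The last claim follows by letting $n\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bertini}]
We use Poonen's theorem with Taylor conditions \cite[Theorem 1.2]{Po}, in the following form. Let $Y\subset\p^{k+1}$ be a finite subscheme, and let $X\subset\p^{k+1}$ be a smooth quasi-projective surface disjoint from $Y$. Trivialize $\mo(1)$ on each component of $Y$ by the first coordinate invertible there, and let $B\subset H^0(\mo_Y)$. As $n\to\infty$, the proportion of forms of degree $n$ which restrict into $B$ and cut out a smooth divisor on $X$ tends to $|B|\,q^{-\ell(Y)}\zeta_X(3)^{-1}$.

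Let $\mathcal B_n$ be the set of $f$ with $C_f\cap U$ smooth. Let $\mu_P$ be the Haar probability measure on $\widehat\mo_{S,P}$. Put $\Omega_P:=\widehat\mo_{S,P}\setminus\mathfrak m_P^2$ for $P\in U$, and $\Omega_P:=\widehat\mo_{S,P}$ for $P\notin U$.

Fix a finite subscheme $Z\subset S$. Take $Y$ to be the union of $o$, $Z$ and the first order neighborhoods in $S$ of the points of $Z$, and take $X=U\setminus Z$. By (\ref{forms}) and Poonen's theorem,
\[\lim_{n\to\infty}\Pr(Z\subset C_f,\ f\in\mathcal B_n)=\prod_P\mu_P(I_{Z,P}\cap\Omega_P).\]
Summing over $Z$, we see that $\lim_n\E[\one_{\mathcal B_n}a_m]$ is the coefficient of $s^m$ in $\prod_P\Phi_P(s)$, where
\[\Phi_P(s):=\sum_I\mu_P(I\cap\Omega_P)\,s^{\dim_{\F_q}\widehat\mo_{S,P}/I}.\]
We have
\[\Phi_P(s)=\begin{cases}1-Q^{-1}+\dfrac{Q^{-1}-Q^{-3}}{1-s_P},&P\in U,\\[2mm]
\prod_{i\geq1}(1-Q^{-1}s_P^i)^{-1},&P\notin U.\end{cases}\]
The first line separates units from equations of smooth germs, and the second is (\ref{lustig}). In both cases $(1-s_P/Q)\Phi_P(s)=1+O(Q^{-5/2})$ for $|s|\leq q^{-3/4}$. So by (\ref{zetaS}) the function $(1-s)(1-qs)\prod_P\Phi_P(s)$ is holomorphic on $|s|<q^{-3/4}$. Therefore
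\[\lim_{m\to\infty}\lim_{n\to\infty}\E[\one_{\mathcal B_n}X_m]=\frac{\eta^2}{1-q^{-1}}\prod_P(1-Q^{-2})\Phi_P(1/q).\]
By Corollary \ref{mainco}, the probability that $f_A\in\mathcal B_n$ converges to this double limit.

As in Lemma \ref{conv}, the constant in front is $\prod_P\prod_{i\geq3}(1-Q^{-i})$. Also $\Phi_P(1/q)$ equals $1+Q^{-2}$ for $P\in U$, and $\prod_{i\geq2}(1-Q^{-i})^{-1}$ for $P\notin U$. So the limit is
\[\prod_{P\in U}\Big((1-Q^{-4})\prod_{i\geq3}(1-Q^{-i})\Big),\]
as claimed.

Finally, $f_A$ is irreducible with probability tending to $1$, by Theorem \ref{mainintro} (1). In that case $\F_q[t][A]\cong\F_q[t,x]/(f_A)$, which is a Dedekind domain if and only if $C_{f_A}\cap\A^2$ is smooth. It remains to note that $\zeta_{\A^2}(i)^{-1}=1-q^{2-i}$.
\end{proof}

\appendix
\section{The proof of Lemma \ref{tail}.}\label{appA}
Write $\Sigma=\Sigma_1+\Sigma_2$, where $\Sigma_1$ consists of the terms with $d\leq\sqrt n$. We bound three events separately.

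\subsection{Reducible polynomials.}
Give $t$ weight $1$ and $x$ weight $k$. Weighted degrees add under multiplication, so a monic factor of $f\in\pn$ of degree $a$ in $x$ satisfies the degree bounds defining $\mathcal P_a$. Hence $f$ is reducible over $\F_q$ with probability at most
\[\sum_{1\leq a\leq n/2}\frac{|\mathcal P_a||\mathcal P_{n-a}|}{|\pn|}=\sum_{1\leq a\leq n/2}q^{-ka(n-a)}\ll q^{-n/2}.\]
If $f$ is irreducible but not absolutely irreducible, it is the norm of such a factor of degree $n/r$ over $\F_{q^r}$, for some divisor $r\geq2$ of $n$. For each $r$ this has probability at most $q^{-kn^2(1-1/r)/2}\leq q^{-n^2/4}$. Therefore
\[\Pr(f\notin\pint)\ll q^{-n/2}\leq q^{-2m}.\]

\subsection{Points of small degree.}
Let $d\leq\sqrt n$. The variable $\nu_d$ is the sum of the indicators of the events $P\in C_f$ with $\deg P=d$. Since $2md\leq n$, Lemma \ref{interp} shows that each has mean $q^{-d}$ and that any $2m$ of them are independent.

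Expand $\E(\nu_d-\lambda_d)^{2m}$ in the centered indicators. Only the terms in which every point occurring is repeated survive, and each central moment of order at least $2$ has absolute value at most $q^{-d}$. A set of size $2m$ has at most $m^{2m}$ partitions into at most $m$ blocks. So
\[\E\Delta_d^{2m}\leq m^{2m}\max(1,\lambda_d)^m,\qquad\text{whence}\quad\|\Delta_d\|_{2m}\ll mq^{d/2}.\]
We also have $\Delta_d\leq\sigma_d\ll q^{2d}$. Taking a weighted geometric mean of the two bounds gives
\[\|\Delta_d\|_{2m}\ll m^{9/10}q^{13d/20}.\]
As $13/20<3/4$, Minkowski's inequality gives $\|\Sigma_1\|_{2m}\leq K'm^{9/10}$ for some $K'=K'(q)$. Hence
\[\Pr(\Sigma_1>\epsilon m/2)\leq\big(2K'\epsilon^{-1}m^{-1/10}\big)^{2m}\ll_\epsilon q^{-2m}.\]

\subsection{Points of large degree.}
Let $d>\sqrt n$. We claim that
\begin{equation}\label{large}
\E[\one_{\pint}\Delta_d]\ll d^5q^{d/2}.
\end{equation}
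If $k<2d$, this follows from (\ref{weil}).

Suppose $k\geq2d$. For a closed point $v\in\A^1$ of degree $d$, let $r_v$ be the number of roots of $f\bmod v$ in the residue field of $v$. The reductions of $f$ at two distinct such points are independent, uniformly random monic polynomials of degree $n$. So the $r_v$ are pairwise independent, with mean $1$ and variance at most $1$. There are $\lambda_d+O(q^{d/2})$ such points $v$.

Any closed point of degree $d$ on $C_f$ not counted by $\sum_vr_v$ lies over one of the $O(q^{d/2})$ closed points of $\p^1$ of degree at most $d/2$. There are at most $n$ points of $C_f$ over each of these. Therefore $\E\Delta_d\ll nq^{d/2}$, which proves (\ref{large}).

By (\ref{large}) and Markov's inequality,
\[\Pr(f\in\pint,\ \Sigma_2>\epsilon m/2)\ll_\epsilon\sum_{d>\sqrt n}d^5q^{-d/4}\ll q^{-\sqrt n/5}\leq q^{-2m}.\]
Adding the three bounds proves Lemma \ref{tail}.\qed

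\section{The proof of Lemma \ref{moment}.}\label{appB}
For $u\in R^n$ let $W\subset R$ be the $\F_q$-span of $u_{e+1},\dots,u_n$. The sums
\[y_j:=\sum_iA_{ij}u_i\qquad(1\leq j\leq n)\]
depend on different columns of $A$, so they are independent. Each is uniformly distributed on an $\F_q$-subspace of $R$.

\subsection{The case $W=R$.}
All the degree bounds in (\ref{degrees}) are nonnegative, so the constant terms of the $A_{ij}$ are free. Hence every $y_j$ is uniform on $R$, and $w(u)=|R|^{-n}$. These $u$ contribute nothing to the sum.

\subsection{The case $W\neq R$.}
For $j>e$ the variable $y_j$ is uniform on a subspace $W'$ which does not depend on $j$. Since $k\geq1$, this subspace contains $W$, $tW$ and all the $u_i$.

Suppose $w(u)\neq0$. Then $xu_j\in W'$ for all $j>e$, so $xW\subset W'$. If $W'$ were equal to $W$, then $W$ would be an $\F_q[t,x]$-submodule containing all the $u_i$. This is impossible, because the $u_i$ generate $R$. So $|W'|\geq q|W|$, and
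\[w(u)\leq(q|W|)^{-(n-e)}.\]
This bound is trivial when $w(u)=0$. It also holds with $|R|^{-n}$ in place of $w(u)$, and hence for $\big|w(u)-|R|^{-n}\big|$.

A given $W$ arises from at most $|R|^e|W|^{n-e}$ vectors $u$, and $R$ has at most $q^{4e^2}$ subspaces over $\F_q$. Therefore
\[\sum_{u\in R^n}\big|w(u)-|R|^{-n}\big|\leq q^{4e^2}\cdot q^{2e^2}\cdot q^{-(n-e)}\leq q^{7e^2-n}.\]
This proves Lemma \ref{moment}.\qed

\end{document}
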